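\documentclass[11pt]{amsproc}

\usepackage{a4wide}
\usepackage{setspace}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\cD}{\mathrm{D}}
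\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spec}{sp}

\title[Isomorphisms of unitary groups]{Abstract isomorphisms between unitary groups of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\onehalfspacing

\begin{abstract}
We prove that a $C^*$-algebra without irreducible representations of dimension one or two is determined, within this class and up to a real-linear $*$-isomorphism, by its unitary group viewed as an abstract group. Every isomorphism of the projective unitary groups is induced by such a $*$-isomorphism. This extends Dye's theorem on factors to all infinite-dimensional simple $C^*$-algebras, with no assumption of continuity, separability or regularity. Neither of the two excluded dimensions can be admitted. As an application, an infinite-dimensional simple unital $C^*$-algebra is determined in the same sense by its abstract automorphism group.
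\end{abstract}

\maketitle

\section{Introduction and preliminaries}

For a $C^*$-algebra $A$, let $\cU(A)$ be its unitary group and $\cU_0(A)$ the connected component of the identity. If $A$ has no unit, then $\cU(A)$ consists of the unitaries in $1+A$. The projective unitary group is
$$\PU(A)\coloneqq\set{\Ad u\mid u\in\cU(A)}\subseteq\Aut(A),$$
which is the quotient of $\cU(A)$ by its center. We define $\PU_0(A)$ in the same way and write $\cD(A)$ for the commutator subgroup of $\PU_0(A)$. A \textbf{real $*$-isomorphism} $\theta\colon A\to B$ is a real-linear bijection that preserves products and adjoints. It induces isomorphisms between all of these groups. The problem addressed here is the converse: does every isomorphism of the abstract groups arise in this way?

In 1955, Dye \cite{Dye} proved that two factors, not of type $\mathrm{I}_{2n}$, with isomorphic unitary groups are linearly or conjugate-linearly $*$-isomorphic. His argument passes from involutions to the lattice of projections. Sakai \cite{Sa55} treated $AW^*$-factors under a continuity assumption. The question for simple $C^*$-algebras was taken up by Al-Rawashdeh, Booth and Giordano \cite{ABG}, who combined Dye's method with classification by $K$-theory. They showed that the abstract unitary group is a complete invariant for unital Kirchberg algebras in the UCT class, and that the \emph{topological} unitary group is a complete invariant for simple unital AH-algebras of slow dimension growth and real rank zero. Giordano and Sierakowski \cite{GS} obtained parallel results for general linear groups. For arbitrary unital $C^*$-algebras, Hatori and Moln\'ar \cite{HM} recovered the Jordan structure from the unitary group as a \emph{metric space}. To the best of our knowledge, the problem for abstract groups has remained open for simple $C^*$-algebras. Such an algebra may have no projections besides $0$ and $1$, in which case Dye's method has nothing to start from.

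Our first theorem solves the problem, and simplicity is not needed. We say that $A$ satisfies \textbf{condition $(*)$} if it has no irreducible representation of dimension one or two.

\begin{thm}\label{thm_main}
Let $A$ and $B$ be $C^*$-algebras satisfying $(*)$, and let $G$ and $H$ be groups with
$$\cD(A)\subseteq G\subseteq\PU(A),\qquad \cD(B)\subseteq H\subseteq\PU(B).$$
For every group isomorphism $\varphi\colon G\to H$ there is a unique real $*$-isomorphism $\theta\colon A\to B$ such that
$$\varphi(\alpha)=\theta\circ\alpha\circ\theta^{-1}\quad\mbox{for all }\alpha\in G.$$
\end{thm}

In particular, the invariant length function $\ell(\alpha)\coloneqq\norm{\alpha-\mathrm{id}}$ is determined by the group structure. The theorem is proved in Section \ref{sec_iso}, where we also deduce the following statement about the unitary groups themselves.

\begin{thm}\label{thm_unitary}
Let $A$ and $B$ satisfy $(*)$. Every group isomorphism $\cU(A)\to\cU(B)$ or $\cU_0(A)\to\cU_0(B)$ has the form $u\mapsto\chi(u)\theta(u)$, where $\theta\colon A\to B$ is a real $*$-isomorphism and $\chi$ is a homomorphism into the center. If $A$ and $B$ are simple and different from $\bbC$ and $M_2(\bbC)$, then
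$$\cU(A)\cong\cU(B)\quad\Longleftrightarrow\quad A\cong B\ \mbox{ or }\ A\cong B^{\rm op}.$$
\end{thm}

This applies, for instance, to the Jiang--Su algebra, to the reduced $C^*$-algebras of non-abelian free groups, and to simple algebras that $K$-theory and traces do not distinguish. A single representation of dimension two can already make the conclusion fail, see Remark \ref{rem_sharp}.

The third theorem allows outer automorphisms. It is proved in Section \ref{sec_aut}.

\begin{thm}\label{thm_aut}
Let $A$ and $B$ be simple unital $C^*$-algebras different from $\bbC$ and $M_2(\bbC)$, and let $G$ and $H$ be groups with $\cD(A)\subseteq G\subseteq\Aut(A)$ and $\cD(B)\subseteq H\subseteq\Aut(B)$. Every group isomorphism $G\to H$ is conjugation by a linear or conjugate-linear $*$-isomorphism $A\to B$. In particular, $\Aut(A)\cong\Aut(B)$ if and only if $A\cong B$ or $A\cong B^{\rm op}$.
\end{thm}

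Our starting point is the method by which Dowerk and Thom \cite{DT2} proved bounded normal generation for the Calkin algebra. They factor a unitary into $2\times2$ blocks and apply an ${\rm SU}(2)$ lemma of Nikolov and Segal \cite{NS} to infinitely many blocks at once, so that the number of conjugates does not depend on the number of blocks. Lemmas \ref{lem_two} and \ref{lem_product} are versions of these two steps that require neither eigenvectors nor projections. The first one produces all small rotations between two spectral regions of a unitary $u$ from just two conjugates of $v^{\pm1}$, where $v$ is \emph{any root} of $u$. We apply it to roots whose images under $\varphi$ tend to the identity. This makes $\varphi$ continuous along rotations, and we can then differentiate it.

Deducing continuity from products of conjugacy classes is an idea of van der Waerden \cite{vdW}. It was used for homomorphisms into separable groups by Dowerk and Thom \cite{DT1} in the case of $\mathrm{II}_1$-factors, and by Chand and Robert \cite{CR} for $C^*$-algebras under a regularity hypothesis. The use of square-zero elements as a substitute for matrix units follows Robert \cite{Ro} and \cite{CR}.

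Throughout, $\fu(A)$ is the real Lie algebra of skew-adjoint elements of $A$. We write $[x,y]=xy-yx$ and $(g,h)=ghg^{-1}h^{-1}$. A non-degenerate representation $\pi$ of $A$ is extended to $\cU(A)$ by $\pi(1+a)=1+\pi(a)$.

\section{Generation of rotations in a $C^*$-algebra}\label{sec_rot}

Let $A$ be a $C^*$-algebra and $u\in\cU(A)$. For open subsets $P,Q$ of the unit circle $\bbT$, let $A_{PQ}=A_{PQ}(u)$ be the closed linear span of the elements
$$f(u)\,a\,g(u),\qquad a\in A,\ f\in C_0(P),\ g\in C_0(Q).$$
We have $A_{PQ}^*=A_{QP}$ and $A_{PQ}A_{RS}\subseteq A_{PS}$, and this product vanishes if $Q\cap R=\emptyset$.

\begin{defn}
We call $P$ and $Q$ \textbf{separated} if their closures are disjoint. In this case
$$\fp_{PQ}(u)\coloneqq\set{x-x^*\mid x\in A_{PQ}(u)}$$
is called a \textbf{rotation space} of $u$.
\end{defn}

For separated $P,Q$ and $x\in A_{PQ}$ we have $x^2=0$ and $\norm{x-x^*}=\norm{x}$. Hence a rotation space is a closed real subspace of $\fu(A)$.

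\begin{lem}\label{lem_basic}
Let $\fp=\fp_{PQ}(u)$ be a rotation space.
\begin{enumerate}
\item[(i)] For every $X\in\fp$, the unitary $e^X$ is a commutator in $\cU_0(A)$. The only element of $\fp$ that is central in $A$ is $0$.
\item[(ii)] If $X,Y\in\fp$ are sufficiently small, then $\log(e^Xe^Ye^X)\in\fp$.
\item[(iii)] The operator $1-\Ad u$ is invertible on $\fp$.
\end{enumerate}
Moreover, every non-central $u\in\cU(A)$ has a non-zero rotation space.
\end{lem}
\begin{proof}
Choose a continuous function $k\colon\bbT\to\bbR$ equal to $0$ on $P$ and to $\pi$ on $Q$. The unitary $s=e^{i(k(u)-k(1))}$ lies in $\cU_0(A)$ and satisfies $sXs^*=-X$ for $X\in\fp$. Thus $e^X=(e^{X/2},s)$, and (i) follows.

For (ii), consider the $C^*$-algebra $C=A_{P\cup Q,P\cup Q}=A_{PP}+A_{PQ}+A_{QP}+A_{QQ}$. Then $\fp=\set{X\in\fu(C)\mid sXs^*=-X}$. The unitary $g=e^Xe^Ye^X\in1+C$ satisfies $sgs^*=g^{-1}$, so its logarithm lies in $\fp$.

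Left and right multiplication by $u$ define commuting invertible operators $L$ and $R$ on $A_{PQ}$, with spectra in $\overline P$ and $\overline Q$. Therefore $R-L$ is invertible, and so is $1-\Ad u=(R-L)R^{-1}$. This gives (iii).

If $u$ is not central, then its image in some irreducible representation $\pi$ has two distinct spectral values. For separated neighborhoods $P,Q$ of these values, irreducibility gives $\pi(A_{PQ})\neq0$.
\end{proof}

The next lemma takes the place of the simultaneous generation of ${\rm SU}(2)$ blocks in \cite[Lemma 2.2]{DT2}. What matters for us is that the number of conjugates does not depend on $N$.

\begin{lem}\label{lem_two}
Let $\fp$ be a rotation space of $u$, and let $v\in\cU(A)$ satisfy $(\Ad v)^N=\Ad u$ for some $N\in\bbN$. There is $\delta>0$ such that for every $X\in\fp$ with $\norm{X}<\delta$ there is $Y\in\fp$ with
$$e^X=\left(e^Yve^{-Y}\right)\left(e^{-Y}v^{-1}e^{Y}\right).$$
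\end{lem}
\begin{proof}
The unitaries $u$ and $v^N$ differ by a central factor. Hence $v$ commutes with $u$, and $\Ad v$ preserves $\fp$. Since
$$1-\Ad u=(1-\Ad v)\left(1+\Ad v+\dots+(\Ad v)^{N-1}\right)$$
with commuting factors, Lemma \ref{lem_basic}(iii) shows that $1-\Ad v$ is invertible on $\fp$. The right-hand side of the required equation is $e^Ye^{-2vYv^*}e^Y$. By Lemma \ref{lem_basic}(ii),
$$F(Y)\coloneqq\log\left(e^Ye^{-2vYv^*}e^Y\right)$$
is an analytic map from a neighborhood of $0$ in $\fp$ to $\fp$. It satisfies $F(0)=0$ and $F'(0)=2(1-\Ad v)$. The inverse function theorem gives the claim.
\end{proof}

We also need a product decomposition for arbitrary unitaries near the identity. Besides rotations it has one more factor, which moves a prescribed rotation space only into a larger one.

\begin{lem}\label{lem_product}
Let $\fp$ be a rotation space of $u$. There are rotation spaces $\fp'\supseteq\fp$ and $\fp_1,\dots,\fp_r$ of $u$, and constants $C,\delta>0$, such that every $g\in\cU(A)$ with $\norm{1-g}<\delta$ can be written as
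$$g=e^{X_1}\cdots e^{X_r}h,\qquad X_m\in\fp_m,\quad h\in\cU(A),\quad h\fp h^*\subseteq\fp',$$
where $\norm{X_m}\leq C\norm{1-g}$ and $\norm{1-h}\leq C\norm{1-g}$.
\end{lem}
\begin{proof}
Let $\fp=\fp_{PQ}(u)$ and choose a continuous $k\colon\bbT\to[0,1]$ equal to $0$ on $P$ and to $1$ on $Q$. The open sets
$$P'=\set{k<1/3},\qquad Q'=\set{k>2/3},\qquad R=\set{0<k<1}$$
cover $\bbT$. Put $\fp'=\fp_{P'Q'}(u)$. Cover $\bbT$ by finitely many open arcs $I_j$, so short that $I_j\cup I_l$ lies in one of $P',Q',R$ whenever $I_j$ and $I_l$ are not separated. Let $f_j\in C_0(I_j)$ be a partition of unity. For $Z\in\fu(A)$ we have
$$Z=\sum_jf_j(u)Zf_j(u)+\sum_{j<l}\big(f_j(u)Zf_l(u)+f_l(u)Zf_j(u)\big).$$
All summands are skew-adjoint. A summand belonging to a separated pair lies in $\fp_{I_jI_l}(u)$, and every other summand lies in $A_{P'P'}$, $A_{Q'Q'}$ or $A_{RR}$. Collecting terms, we obtain bounded real-linear maps with
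$$Z=T_1Z+\dots+T_rZ+S_1Z+S_2Z+S_3Z,$$
where $T_m$ takes values in a rotation space $\fp_m$ of $u$, and $S_1,S_2,S_3$ take values in $\fu(A_{P'P'})$, $\fu(A_{Q'Q'})$, $\fu(A_{RR})$. Define
$$\Phi(Z)=e^{T_1Z}\cdots e^{T_rZ}\,h(Z),\qquad h(Z)=e^{S_1Z}e^{S_2Z}e^{S_3Z}.$$
The derivative of $\log\circ\,\Phi$ at $0$ is the identity of $\fu(A)$. Thus every $g$ close to $1$ equals $\Phi(Z)$ for some $Z$ with $\norm{Z}\leq2\norm{1-g}$, which gives the estimates.

Since $R$ is disjoint from $P\cup Q$, the unitary $e^{S_3Z}$ commutes with $\fp$. Conjugation by $e^{S_1Z}$ and $e^{S_2Z}$ preserves $A_{P'Q'}$. Hence $h(Z)\fp h(Z)^*\subseteq\fp'$.
\end{proof}

\section{Lie ideals and Lie homomorphisms}\label{sec_lie}

We begin with the description of weakly closed Lie ideals in a von Neumann algebra. It is known, and the argument goes back to Herstein \cite{He}. We write $c(e)$ for the central support of a projection $e$.

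\begin{lem}\label{lem_ideal}
Let $M$ be a von Neumann algebra with center $\cZ$.
\begin{enumerate}
\item[(i)] If $T\subseteq M$ is a weak$^*$ closed $*$-subalgebra with $[T,M]\subseteq T$, then $c(e)c(1-e)M\subseteq T$ for every projection $e\in T$.
\item[(ii)] If $\fL$ is a weak$^*$ closed Lie ideal of $\fu(M)$, then $\fL+\fu(\cZ)=\fu(zM)+\fu(\cZ)$ for some central projection $z$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For $m\in M$ we have $em(1-e)=e[e,m]\in T$. The weak$^*$ closed $*$-algebra generated by $eM(1-e)$ is $c(e)c(1-e)M$.

(ii) Put $L=\fL+i\fL$ and $T=\set{x\in M\mid [x,M]\subseteq L}$. The identity $[xy,m]=[x,ym]+[y,mx]$ shows that $T$ is a von Neumann subalgebra. It contains $L+\cZ$, so (i) applies. For $x\in T$ and $Z\in\fu(M)$, the power series of $e^{\ad Z}$ gives $e^Zxe^{-Z}-x\in L$. By Dixmier's averaging theorem, $x\in L+\cZ$. Thus $T=L+\cZ$. Let $z$ be the largest central projection with $zM\subseteq T$. By (i), $(1-z)e$ is central for every projection $e\in T$. Hence $T=zM+\cZ$.
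\end{proof}

The following consequence will let us recover the algebra from group commutators.

\begin{lem}\label{lem_generate}
If $A$ satisfies $(*)$, then $A$ is generated as a closed real algebra by the elements $(g,h)-1$, where $g$ and $h$ run through the commutator subgroup of $\cU_0(A)$.
\end{lem}
\begin{proof}
Let $A_0$ be the closed real algebra in question. It is self-adjoint and invariant under conjugation by $\cU(A)$, so $[\fu(A),A_0]\subseteq A_0$.

Let $u\in\cU(A)$, let $P,Q$ be separated and $x\in A_{PQ}(u)$. Put $X=x-x^*$ and $X'=ix+ix^*$. By Lemma \ref{lem_basic}(i) and the expansion $(e^{tX},e^{tX'})=1+t^2[X,X']+O(t^3)$, we have $[X,X']\in A_0$. Therefore
$$[X,[X,X']]=y-y^*\in A_0,\qquad\mbox{where } y=-4i\,xx^*x.$$
Every $y\in A_{PQ}$ occurs here: take for $x$ a suitable scalar multiple of $y\abs{y}^{-2/3}$, which is a norm limit of elements $y\,q(y^*y)$ with $q$ a polynomial. So $A_0$ contains all rotation spaces.

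Now let $P,Q,R$ be pairwise separated, $x\in A_{PQ}$ and $y\in A_{QR}$. Then $xy=(x-x^*)(y-y^*)\in A_0$. Replacing $x$ by $ix$, we see that $xy$ lies in the complex $C^*$-subalgebra $J=A_0\cap iA_0$. The weak$^*$ closure $T$ of $J$ in $M=A^{**}$ satisfies $[T,M]\subseteq T$ and contains the left support $e$ of $xy$. As $(xy)^2=0$, we have $c(e)\leq c(1-e)$, and Lemma \ref{lem_ideal}(i) gives $c(e)M\subseteq T$. Consequently $J=T\cap A$ contains the closed ideal $I$ generated by all such products $xy$, for all choices of $u,P,Q,R$.

Let $\pi$ be an irreducible representation of $A$. By $(*)$ and Kadison's transitivity theorem, there is a self-adjoint $a\in A$ such that $\pi(a)$ has the eigenvalues $1,2,3$. Take $u=e^{ia}$ and small arcs $P,Q,R$ around $e^{i},e^{2i},e^{3i}$. Irreducibility gives $\pi(A_{PQ}A_{QR})\neq0$. So no irreducible representation vanishes on $I$, and $I=A$.
\end{proof}

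Let $\cH$ be a Hilbert space of dimension at least two, and put
$$\fd=\fd(\cH)\coloneqq\fu(B(\cH))/i\bbR.$$
The norm of the class of $T$ is taken to be the diameter of $\spec(T)$. This is twice the quotient norm, and it equals the norm of $\ad T$ on $B(\cH)$. The space $\fd$ is a dual Banach space and its bracket is separately weak$^*$ continuous. By Lemma \ref{lem_ideal}(ii), its only weak$^*$ closed ideals are $0$ and $\fd$. Since $\fd$ is not abelian, its center is zero and its brackets span a weak$^*$ dense subspace.

\begin{lem}\label{lem_spec}
Let $T\in\fd$. The operator $\ad T$ on $\fd$ has norm at least $\norm{T}$. If $T\neq0$ and $(\ad T)^3=-\ad T$, then $T=ip+i\bbR$ for a unique projection $p\neq0,1$.
\end{lem}
\begin{proof}
Write $T=ih+i\bbR$ and let $\lambda\neq\mu$ lie in $\spec(h)$. Choose unit vectors $\xi,\eta$ in the spectral subspaces of $h$ for small disjoint intervals around $\lambda,\mu$. The elements $S=\xi\eta^*-\eta\xi^*$ and $S'=i(\xi\eta^*+\eta\xi^*)$ have norm $2$ in $\fd$. Up to arbitrarily small errors, $[T,S]=(\lambda-\mu)S'$ and $[T,S']=-(\lambda-\mu)S$. This proves the first claim. The cubic relation forces $\abs{\lambda-\mu}=1$ for every such pair, so that $\spec(h)$ consists of two points at distance one.
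\end{proof}

In the next proof, the treatment of projections follows the pattern familiar from Miers' work on Lie isomorphisms of factors \cite{Mi}.

\begin{prop}\label{prop_lie}
Let $A$ satisfy $(*)$, let $\fl$ be a closed Lie ideal of $\fu(A)$, and let $\Psi\colon\fl\to\fd(\cH)$ be a bounded Lie homomorphism with weak$^*$ dense range. There is an irreducible $*$-homomorphism $\sigma\colon A\to B(\cH)$, linear or conjugate-linear, such that $\Psi(X)=\sigma(X)+i\bbR$ for all $X\in\fl$.
\end{prop}
\begin{proof}
We first reduce to a factor. Let $M=A^{**}$, with center $\cZ$. The weak$^*$ closure $\fL$ of $\fl$ in $\fu(M)$ is a Lie ideal and is the bidual of $\fl$. So $\Psi$ extends to a weak$^*$ continuous map on $\fL$, which is a Lie homomorphism by separate continuity of the brackets. It vanishes on $\fL\cap\cZ$ because $\fd$ has trivial center.

Choose $z$ for $\fL$ as in Lemma \ref{lem_ideal}(ii). The closed Lie algebra $\mathfrak c=\fu(\cZ+(1-z)M)$ commutes with $\fL$, and we have $\fL+\mathfrak c=\fu(M)$ and $\fL\cap\mathfrak c\subseteq\cZ$. It follows that the kernel $\fK$ of $\Psi$ on $\fL$ is a weak$^*$ closed Lie ideal of $\fu(M)$. Let $z'$ be a central projection for $\fK$ as in Lemma \ref{lem_ideal}(ii). Extend $\Psi$ by zero on $\mathfrak c$. This gives a Lie homomorphism on $\fu(M)$, bounded by the open mapping theorem. It vanishes on the complement of the summand $N=z(1-z')M$, and its kernel on $\fu(N)$ is the center of $\fu(N)$.

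If $N=N_1\oplus N_2$, then the weak$^*$ closures of $\Psi(\fu(N_1))$ and $\Psi(\fu(N_2))$ are commuting ideals of $\fd$. One of them is zero, and the corresponding summand is abelian, hence zero by $(*)$. Thus $N$ is a factor. Again by $(*)$, it is neither $\bbC$ nor $M_2(\bbC)$. From now on we work in $N$.

Let $e\neq0,1$ be a projection. The relation $(\ad ie)^3=-\ad ie$ passes to $\ad\Psi(ie)$ by weak$^*$ density. By Lemma \ref{lem_spec},
$$\Psi(ie)=i\,p(e)+i\bbR$$
for a unique projection $p(e)\neq0,1$. Uniqueness gives $p(1-e)=1-p(e)$.

Let $e,f$ be non-zero orthogonal projections with $e+f\neq1$. The commutator $[p(e),p(f)]$ is scalar, and compressing by $p(e)$ shows that it is zero. Furthermore,
$$p(e)+p(f)=p(e+f)+\kappa(e,f)$$
for a scalar $\kappa(e,f)$. Comparing spectra, we find two possibilities. Either $\kappa(e,f)=0$ and $p(e)\perp p(f)$, or $\kappa(e,f)=1$ and $1-p(e)\perp1-p(f)$.

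We claim that $\kappa$ is constant. Let $e,f,g$ be non-zero and pairwise orthogonal. If $\kappa(e,f)=0$ and $\kappa(e,g)=1$, then $p(f)\leq1-p(e)\leq p(g)$, which contradicts both possibilities for the pair $f,g$. Hence $\kappa(e,f)=\kappa(e,g)$. Taking $g=1-e-f$, we see that $\kappa(e,f)$ does not change when $f$, or by symmetry $e$, is replaced by a non-zero subprojection. Also, $\kappa$ is invariant under unitary conjugation, because $\Psi\circ e^{\ad Z}=e^{\ad\Psi(Z)}\circ\Psi$.

Given two pairs $e,f$ and $e',f'$, choose a non-zero projection $q$ that is subequivalent to all four of them and to $1-e-f$ and $1-e'-f'$. Choose subprojections $e_0,f_0,e_0',f_0'$ of $e,f,e',f'$ equivalent to $q$. Then $1-e_0-f_0$ and $1-e_0'-f_0'$ are equivalent. Indeed, for finite $q$ they are complements of equivalent finite projections, and for infinite $q$ both are equivalent to $1$. So the pairs $e_0,f_0$ and $e_0',f_0'$ are unitarily conjugate, which proves the claim.

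Put $\eps=1$ and $p_0=p$ if $\kappa=0$, and put $\eps=-1$ and $p_0=1-p$ if $\kappa=1$. With $p_0(0)=0$ and $p_0(1)=1$, the map $p_0$ is additive on orthogonal projections, and $\Psi(ie)=\eps i\,p_0(e)+i\bbR$. For self-adjoint $x\in N$, let $J(x)$ be the self-adjoint operator determined by
$$\Psi(ix)=\eps iJ(x)+i\bbR,\qquad\min\spec J(x)=\min\spec x.$$
The map $J$ is norm continuous, and $J(\sum_j\lambda_je_j)=\sum_j\lambda_jp_0(e_j)$ for every finite partition of unity $(e_j)$. Hence $J(x^2)=J(x)^2$ and $J(\lambda x+\mu)=\lambda J(x)+\mu$ for all self-adjoint $x$ and $\lambda,\mu\in\bbR$.

To see that $J$ is additive, write $J(x\pm y)=J(x)\pm J(y)+c_\pm$ with $c_\pm\in\bbR$. Apply $J$ to the identity $(x+y)^2+(x-y)^2=2x^2+2y^2$ and compute modulo scalars. This shows that $c_+J(x+y)+c_-J(x-y)$ is scalar, and therefore so is $c_+(x+y)+c_-(x-y)$. If $1,x,y$ are linearly independent, we get $c_+=0$. Otherwise one of $x,y$ is an affine function of the other, and $c_+=0$ is already known.

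Thus $J$ extends to a Jordan $*$-homomorphism $N\to B(\cH)$ with weak$^*$ dense range. By St{\o}rmer's theorem \cite[Theorem 3.3]{St}, a central projection in the von Neumann algebra generated by the range splits such a map into a homomorphism and an anti-homomorphism. So $J$ is one or the other. Since $\eps J$ preserves brackets modulo scalars and $\fd$ is not abelian, $J$ is a homomorphism if $\eps=1$ and an anti-homomorphism if $\eps=-1$. Take $\sigma(a)=J(a)$ in the first case and $\sigma(a)=J(a^*)$ in the second, and compose with the canonical map $A\to N$.
\end{proof}

\section{Isomorphisms of projective unitary groups}\label{sec_iso}

Fix $A,B,G,H$ and $\varphi$ as in Theorem \ref{thm_main}. We abbreviate $\varphi(\Ad u)$ to $\varphi(u)$. The length $\ell$ is subadditive on $H$ and invariant under conjugation and inversion.

\begin{defn}
A unitary $u\in\cU(A)$ is \textbf{admissible} if $\Ad u\in G$ and $\varphi(u)=\Ad e^W$ for some $W\in\fu(B)$ such that $\Ad e^{tW}\in H$ for all $t\in\bbR$. We denote by $\cX$ the union of all rotation spaces of admissible unitaries.
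\end{defn}

The set $\cX$ is invariant under $G$. By Lemma \ref{lem_basic}(i), $\Ad e^X\in G$ for every $X\in\cX$.

\begin{lem}\label{lem_cont}
For every $X\in\cX$ there is a unique bounded $*$-derivation $\psi(X)$ of $B$ such that $\varphi(e^{tX})=e^{t\psi(X)}$ for all $t\in\bbR$. For every rotation space $\fp$ of an admissible unitary there is $C>0$ with
$$\ell(\varphi(e^X))\leq C\norm{X},\qquad\norm{\psi(X')-\psi(X)}\leq C\norm{X'-X}\qquad\mbox{for all }X,X'\in\fp.$$
\end{lem}
\begin{proof}
Let $\fp$ be a rotation space of $u$, with $u$ and $W$ as in the definition. For $N\in\bbN$ choose $v\in\cU(A)$ with $\varphi(v)=\Ad e^{W/N}$. As $\varphi$ is injective, $(\Ad v)^N=\Ad u$. Lemma \ref{lem_two} yields $\delta_N>0$ such that
$$\ell(\varphi(e^X))\leq2\,\ell(\varphi(v))\leq4\norm{W}/N\qquad\mbox{for all }X\in\fp\mbox{ with }\norm{X}<\delta_N.$$
So $X\mapsto\varphi(e^X)$ is norm continuous at $0\in\fp$. In particular, each one-parameter group $t\mapsto\varphi(e^{tX})$ is norm continuous, and its generator $\psi(X)$ is a bounded $*$-derivation. Clearly $\psi(tX)=t\psi(X)$.

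Choose $\delta>0$ with $\ell(\varphi(e^X))\leq1/2$ whenever $X\in\fp$ and $\norm{X}\leq\delta$. For such $X$ we have $t\psi(X)=\log\varphi(e^{tX})$ on $[0,1]$, since both sides are analytic in $t$ and agree near $0$. Hence $\norm{\psi(X)}\leq1$. With $C=1/\delta$ we obtain $\ell(\varphi(e^X))\leq\norm{\psi(X)}\leq C\norm{X}$ for all $X\in\fp$.

Finally, by Lemma \ref{lem_basic}(ii) we have, for small $t$,
$$e^{-tX/2}e^{tX'}e^{-tX/2}=e^{Y_t},\qquad Y_t\in\fp,\quad Y_t=t(X'-X)+O(t^2).$$
Apply $\varphi$ and the first estimate, divide by $t$, and let $t\to0$. This gives the second estimate.
\end{proof}

Uniqueness of the generator implies
\begin{equation}\label{eq_equiv}
\psi(gXg^*)=\varphi(g)\,\psi(X)\,\varphi(g)^{-1}\qquad\mbox{for }X\in\cX,\ \Ad g\in G.
\end{equation}
The constant in Lemma \ref{lem_cont} depends on the rotation space. The product decomposition allows us to compare different spaces.

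\begin{lem}\label{lem_orbit}
For every $X\in\cX$ there is $C_X>0$ such that every $g\in\cU(A)$ sufficiently close to $1$ satisfies $gXg^*\in\cX$ and
$$\norm{\psi(gXg^*)-\psi(X)}\leq C_X\norm{1-g}.$$
\end{lem}
\begin{proof}
Let $X\in\fp$, a rotation space of an admissible unitary. By Lemma \ref{lem_product}, write $g=g_1h$ with $g_1=e^{X_1}\cdots e^{X_r}$. Both $X$ and $X'=hXh^*$ lie in $\fp'$, and $\Ad g_1\in G$. Thus $gXg^*=g_1X'g_1^*\in\cX$, and \eqref{eq_equiv} gives
$$\norm{\psi(gXg^*)-\psi(X)}\leq\norm{\psi(X')-\psi(X)}+2\,\ell(\varphi(g_1))\norm{\psi(X)}.$$
Both terms are $O(\norm{1-g})$ by Lemma \ref{lem_cont}, applied to the finitely many spaces $\fp',\fp_1,\dots,\fp_r$.
\end{proof}

Let $\pi\colon B\to B(\cH)$ be an irreducible representation. By the Kadison--Sakai theorem \cite[Section 4.1]{Sa}, for every $*$-derivation $d$ of $B$ there is $T\in\fu(B(\cH))$ with $\pi(d(b))=[T,\pi(b)]$ for all $b\in B$. The class of $T$ in $\fd(\cH)$ is unique. The resulting Lie homomorphism $d\mapsto T+i\bbR$ is contractive by Kaplansky's density theorem. We write $\psi_\pi(X)\in\fd(\cH)$ for the image of $\psi(X)$.

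\begin{prop}\label{prop_rep}
If $\psi_\pi$ is not identically zero, then there is an irreducible $*$-homomorphism $\sigma_\pi\colon A\to B(\cH)$, linear or conjugate-linear, such that
\begin{equation}\label{eq_rep}
\pi(w)\in\bbT\cdot\sigma_\pi(u)\qquad\mbox{whenever }\Ad u\in G\mbox{ and }\varphi(u)=\Ad w.
\end{equation}
\end{prop}
\begin{proof}
Let $\mathfrak e\neq0$ be the weak$^*$ closed span of $\psi_\pi(\cX)$ in $\fd=\fd(\cH)$. By \eqref{eq_equiv} and the surjectivity of $\varphi$, it is invariant under $\Ad\pi(w)$ whenever $\Ad w\in H$. Taking $w=(e^{tY},e^{tY'})$ with $Y,Y'\in\fu(B)$ and expanding to second order, we see that $\mathfrak e$ is invariant under $\ad\pi([Y,Y'])$. The elements $\pi([Y,Y'])$ span a weak$^*$ dense subspace of $\fd$. So $\mathfrak e$ is an ideal, and $\mathfrak e=\fd$.

Let $\fg\subseteq\fu(A)\oplus\fd$ be the norm closed real span of the pairs $(X,\psi_\pi(X))$ with $X\in\cX$. Differentiating \eqref{eq_equiv} along $g=e^{tX'}$, for $X'\in\cX$, shows that $\fg$ is a Lie subalgebra. We claim that
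\begin{equation}\label{eq_closed}
\norm{[T,\psi_\pi(X)]}\leq C_X\norm{Z}\qquad\mbox{for all }(Z,T)\in\fg,\ X\in\cX.
\end{equation}
For $Z=\sum_{j=1}^nX_j$ and $T=\sum_{j=1}^n\psi_\pi(X_j)$ with $X_j\in\cX$, apply Lemma \ref{lem_orbit} and \eqref{eq_equiv} to $g=e^{tX_1}\cdots e^{tX_n}$, divide by $t$, and let $t\to0$. The general case follows by continuity. If $(0,T)\in\fg$, then \eqref{eq_closed} and $\mathfrak e=\fd$ show that $T$ is central, so $T=0$. Thus $\fg$ is the graph of a Lie homomorphism $\Psi\colon\fl\to\fd$, defined on a Lie subalgebra $\fl\subseteq\fu(A)$, with weak$^*$ dense range.

To bound $\Psi$, we use the Fourier series argument for Bernstein's inequality. Extend the function $s\mapsto s$ from $[-2,2]$ to a smooth odd real function of period $2\pi$. Its Fourier series provides real numbers $c_k$ with $K\coloneqq\sum_{k\in\mathbb Z}\abs{c_k}<\infty$ and $is=\sum_kc_ke^{iks}$ for $\abs{s}\leq2$. For $Z\in\fu(A)$ with $\norm{Z}\leq1$ it follows that
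$$\ad Z=\sum_{k}c_k\,e^{k\ad Z}.$$
Indeed, this is clear for skew-adjoint contractions with finite spectrum in $A^{**}$, and $Z$ is a norm limit of those. Now assume in addition that $Z\in\fl$, and put $\zeta=(Z,\Psi(Z))$. The operators $e^{k\ad\zeta}$ are isometric in both coordinates and preserve $\fg$. Hence the operator $\ad\zeta-\sum_kc_ke^{k\ad\zeta}$ preserves $\fg$. Its first coordinate is zero and $\fg$ is a graph, so it vanishes on $\fg$. Therefore
$$\ad\Psi(Z)=\sum_kc_k\,e^{k\ad\Psi(Z)}$$
on the range of $\Psi$. The series converges in operator norm, so both sides are weak$^*$ continuous and agree on all of $\fd$. Lemma \ref{lem_spec} gives $\norm{\Psi(Z)}\leq K$.

Since $\Psi$ is bounded and has closed graph, $\fl$ is the closed span of $\cX$. For $X\in\cX$ and $Z\in\fu(A)$, Lemma \ref{lem_orbit} gives $e^{tZ}Xe^{-tZ}\in\cX$ for small $t$, and so $[Z,X]\in\fl$. Thus $\fl$ is a Lie ideal. Proposition \ref{prop_lie} provides $\sigma_\pi$ with $\psi_\pi(X)=\sigma_\pi(X)+i\bbR$ for all $X\in\cX$.

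If $\varphi(u)=\Ad w$, then \eqref{eq_equiv} says that $\Ad\pi(w)$ and $\Ad\sigma_\pi(u)$ agree on $\psi_\pi(\cX)$, and hence on $\fd$. A projection different from $0$ and $1$ is determined by its class modulo scalars. So $\sigma_\pi(u)^*\pi(w)$ commutes with all projections and is scalar.
\end{proof}

It remains to assemble these representations.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\Pi$ be a set of representatives for the irreducible representations $\pi$ of $B$ with $\psi_\pi\neq0$. We first show that $I\coloneqq\bigcap_{\pi\in\Pi}\ker\pi$ is zero. For $b\in I$ and $X\in\cX$, the element $\psi(X)(b)$ vanishes in every irreducible representation $\pi$, since either $\pi(b)=0$ or $\psi_\pi=0$. Thus $\varphi(e^{tX})$ fixes $I$ pointwise.

Suppose that $I\neq0$. By $(*)$, $I$ is not commutative, so there is a non-central unitary in $1+I$. Its rotation spaces are contained in $I$, because one of any two separated sets misses $1\in\bbT$. By Lemma \ref{lem_basic}, we find $W\in\fu(I)$ with $\Ad e^{tW}\in H$ for all $t$ and $\Ad e^W\neq\mathrm{id}$. Choose $u$ with $\varphi(u)=\Ad e^W$. Then $u$ is admissible and non-central, so some rotation space $\fp$ of $u$ contains an element $X\neq0$. As $\varphi(e^{tX})$ fixes $W$, it commutes with $\varphi(u)$. Hence $\Ad e^{tX}$ commutes with $\Ad u$ for all $t$, which means that $X-uXu^*\in\fp$ is central. By Lemma \ref{lem_basic}(i) and (iii), $X=0$. This contradiction shows that $I=0$.

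Next, let $I'=\bigcap_{\pi\in\Pi}\ker\sigma_\pi$, a closed ideal of $A$. If $I'\neq0$, then in the same way we find a unitary $u\in1+I'$ with $\mathrm{id}\neq\Ad u\in G$. Write $\varphi(u)=\Ad w$. By \eqref{eq_rep}, $\pi(w)$ is scalar for every $\pi\in\Pi$. Since $I=0$, the unitary $w$ is central, contrary to the injectivity of $\varphi$. So $I'=0$.

Consequently $\rho=\bigoplus_{\pi\in\Pi}\pi$ and $\sigma=\bigoplus_{\pi\in\Pi}\sigma_\pi$ are isometric real-linear $*$-homomorphisms on $B$ and $A$. If $\varphi(u_j)=\Ad w_j$ for $j=1,2$, then the scalars in \eqref{eq_rep} cancel in the commutator, and
$$\sigma\big((u_1,u_2)-1\big)=\rho\big((w_1,w_2)-1\big).$$
By Lemma \ref{lem_generate}, the elements on the left generate $\sigma(A)$ as a closed real algebra, and those on the right generate $\rho(B)$. Thus $\sigma(A)=\rho(B)$, and $\theta\coloneqq\rho^{-1}\circ\sigma$ is a real $*$-isomorphism.

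If $\varphi(u)=\Ad w$, then $\theta(u)^*w$ is scalar in every $\pi\in\Pi$, hence central. So $\varphi(\Ad u)=\Ad\theta(u)=\theta\circ\Ad u\circ\theta^{-1}$. Any real $*$-isomorphism with this property sends $(u_1,u_2)-1$ to $(w_1,w_2)-1$, and uniqueness follows from Lemma \ref{lem_generate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unitary}]
The centers of $\cU(A)$ and $\cU_0(A)$ consist of those of their elements that commute with $A$. Hence an isomorphism $\Phi$ as in the statement descends to the projective groups. Theorem \ref{thm_main} gives a real $*$-isomorphism $\theta$ such that $\chi(u)\coloneqq\Phi(u)\theta(u)^{-1}$ is central for all $u$. Then $\chi$ is a homomorphism.

If $B$ is simple, any $\pi\in\Pi$ is faithful, and $\pi\circ\theta=\sigma_\pi$ shows that $\theta$ is linear or conjugate-linear. In the latter case $a\mapsto\theta(a^*)$ is a $*$-isomorphism from $A$ onto $B^{\rm op}$. Conversely, $u\mapsto u^*$ is an isomorphism from $\cU(B)$ onto $\cU(B^{\rm op})$.
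\end{proof}

\begin{rem}\label{rem_sharp}
Both dimensions in $(*)$ have to be excluded. For dimension one, note that $\cU(C[0,1])\cong\bbT\times V\cong\bbT=\cU(\bbC)$, where $V$ is a rational vector space of dimension $2^{\aleph_0}$.

For dimension two, let $F$ be a type III factor with separable predual that is not anti-isomorphic to itself \cite{Co}. It is a simple $C^*$-algebra. Fix a unital copy of $M_2(\bbC)$ in $F$ and put $C=\set{f\in C([0,1],F)\mid f(0)\in M_2(\bbC)}$. Let $\overline C$ be $C$ with the conjugate scalar multiplication. With $j=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, the map $\tau(x)=j\overline xj^{-1}$ is a conjugate-linear automorphism of $M_2(\bbC)$ of order two, and $\tau(x)=\det(x)^{-1}x$ for unitary $x$. Consider the $C^*$-algebras
$$A=\set{f\oplus g\in C\oplus C\mid f(0)=g(0)},\qquad B=\set{f\oplus g\in C\oplus\overline C\mid f(0)=\tau(g(0))}.$$
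Each has exactly one finite-dimensional irreducible representation up to equivalence, and it has dimension two. The map $f\oplus g\mapsto f\oplus\det(g(0))^{-1}g$, with the scalar multiplication of $C$, is an isomorphism of topological groups from $\cU(A)$ onto $\cU(B)$.

The centers of $A$ and $B$ are isomorphic to $C[-1,1]$. A real $*$-isomorphism would therefore send $i1$ to $\pm i1$, and so be linear or conjugate-linear. But all infinite-dimensional simple quotients of $A$ are isomorphic to $F$, whereas both $F$ and $F^{\rm op}$ are quotients of $B$. Hence there is no real $*$-isomorphism between $A$ and $B$.
\end{rem}

\section{Automorphism groups of simple $C^*$-algebras}\label{sec_aut}

To apply Theorem \ref{thm_main} to a group of automorphisms, we have to recognize $\cD(A)$ inside it. For this we use the theorem of Chand and Robert \cite{CR} that, for every simple unital $C^*$-algebra $A\neq\bbC$, the commutator subgroup of $\cU_0(A)$ is simple modulo its center.

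\begin{proof}[Proof of Theorem \ref{thm_aut}]
Both algebras satisfy $(*)$. By Lemma \ref{lem_generate}, the center of the commutator subgroup of $\cU_0(A)$ consists of scalars. So $\cD(A)$ is a simple group, and it is normal in $\Aut(A)$.

Its centralizer in $\Aut(A)$ is trivial. Indeed, if $\alpha$ centralizes $\cD(A)$, then $\alpha(g)\in\bbT\cdot g$ for every $g$ in the commutator subgroup of $\cU_0(A)$. Thus $\alpha$ fixes the generators in Lemma \ref{lem_generate}.

A non-trivial normal subgroup of $G$ therefore does not commute with $\cD(A)$. It meets $\cD(A)$ non-trivially and hence contains it. So $\cD(A)$ is the smallest non-trivial normal subgroup of $G$, and the same holds for $\cD(B)$ in $H$. An isomorphism $\varphi\colon G\to H$ thus maps $\cD(A)$ onto $\cD(B)$. By Theorem \ref{thm_main}, this restriction is conjugation by a real $*$-isomorphism $\theta$, which is linear or conjugate-linear as in the proof of Theorem \ref{thm_unitary}. For $\alpha\in G$, the automorphisms $\varphi(\alpha)$ and $\theta\circ\alpha\circ\theta^{-1}$ act on $\cD(B)$ by the same conjugation. Since the centralizer of $\cD(B)$ is trivial, they coincide.
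\end{proof}

We close with the Calkin algebra $\mathcal C$. It has $2^{\aleph_1}$ automorphisms under the continuum hypothesis \cite{PW}, while all of its automorphisms are inner under the open coloring axiom \cite{Fa}. Theorem \ref{thm_main} identifies the automorphism group of $\PU(\mathcal C)$ with the group of linear or conjugate-linear $*$-automorphisms of $\mathcal C$, in which $\Aut(\mathcal C)$ has index two.

\begin{cor}
The outer automorphism group of the abstract group $\PU(\mathcal C)$ has order two under the open coloring axiom, and cardinality $2^{\aleph_1}$ under the continuum hypothesis.
\end{cor}

\end{document}
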